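\documentclass[11pt,a4paper]{article}
\usepackage{jheppub}
\usepackage{amsthm,mathtools}

\title{Mirror Symmetry of Blocks in the 3d ADHM Quiver Gauge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\abstract{We determine the action of 3d mirror symmetry on the hemisphere partition functions of the $\mathcal N=4$ $U(N)$ gauge theory with one adjoint and one fundamental hypermultiplet, for every $N$ and every vacuum, with all fugacities turned on. We prove that the half index of each exceptional Dirichlet boundary condition equals its own mirror image as a formal series in the flavour and topological fugacities. As meromorphic functions, the blocks and their mirror images are two bases of solutions of the same $q$-difference equations. They are related by a unitriangular matrix, elliptic in both fugacities, which is the pole subtraction matrix of Aganagic and Okounkov. In geometric terms, this proves the mirror self-symmetry of the K-theoretic vertex function and of the elliptic stable envelopes of the Hilbert scheme of points in $\mathbb C^2$.}

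\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\K}{\mathbb K}
\newcommand{\Hilb}{\mathrm{Hilb}^N(\mathbb C^2)}
\newcommand{\Stab}{\mathrm{Stab}}

\begin{document}
\maketitle

\section{Introduction}

Mirror symmetry of three dimensional $\mathcal N=4$ gauge theories \cite{IS} exchanges Higgs and Coulomb branches, and masses with FI parameters. On the physics side, a fine probe of the duality is given by the holomorphic blocks \cite{BDP} from which partition functions on closed three-manifolds are assembled. Blocks can be realised as hemisphere partition functions with exceptional Dirichlet boundary conditions, one for each massive vacuum \cite{BDGH,BCZ}. The duality is expected to mix them by a triangular matrix \cite{Okazaki,BZ}.

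On the mathematical side, the vortex part of a block is the K-theoretic vertex function counting quasimaps to the Higgs branch \cite{Okounkov}. The proposal of Aganagic and Okounkov is that vertex functions of mirror varieties solve the same $q$-difference equations and are related by the elliptic stable envelopes of \cite{AO}. This has been proved for hypertoric varieties \cite{SZ}, for cotangent bundles of complete flag varieties \cite{Dinkins} (see also \cite{NS}) and, by Botta and Dinkins, for bow varieties of finite type $A$ \cite{BD}. The corresponding symmetry of stable envelopes in finite type $A$ is due to Botta and Rim\'anyi \cite{BR}. Affine type $A$, and in particular the Hilbert scheme $\Hilb$, is left open in \cite{BD}.

The Hilbert scheme is the Higgs branch of the ADHM quiver theory, the self-mirror \cite{dBHOO} gauge theory of $N$ M2-branes. Crew, Dorey and Zhang \cite{CDZ} computed its blocks $\cZ_\lambda=e^{\phi_\lambda}\cI_\lambda$, which are labelled by partitions $\lambda$ of $N$. They tested mirror symmetry in two limits: a Verma character limit, where it becomes the hook formula for reverse plane partitions, and a limit $q\to0$, which they checked order by order. Other known results also concern degenerations. Dinkins and Smirnov \cite{DS1,DS2} evaluated the vertex at infinite mass. Koroteev and Zeitlin \cite{KZ} showed self-duality of the quantum K-theory ring, that is, of the Bethe equations which govern the limit $q\to1$.

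In this paper we prove the duality without taking any limit. Let $z$ and $\zeta$ be the flavour and topological fugacities and $t$ the R-symmetry fugacity. Our first result, theorem \ref{thm:formal}, is that for every $\lambda$
\begin{equation}
\cI_\lambda(\zeta,z;q,t^{-1})=\cI_\lambda(z,\zeta;q,t)\qquad\text{as formal power series in }z,\zeta .
\end{equation}
Summing this series in the two possible orders gives, in general, different functions. Our second result, theorem \ref{thm:analytic}, is the exact relation between them for generic $q,t$:
\begin{equation}
\cI_\lambda(\zeta,z;q,t^{-1})=\cI_\lambda(z,\zeta;q,t)+\sum_{\mu:\,c_\mu<c_\lambda}S_{\lambda\mu}\,\cI_\mu(z,\zeta;q,t).
\end{equation}
Here $c_\lambda$ is the total content of $\lambda$, and $e^{\phi_\lambda-\phi_\mu}S_{\lambda\mu}$ is $q$-periodic in both $z$ and $\zeta$. We characterise $S$ uniquely. The pole subtraction theorem of \cite{AO} then identifies it with the normalised elliptic stable envelope of $\Hilb$, whose mirror self-symmetry follows. To our knowledge these statements were previously conjectural. Consequences of the expected self-duality are explored in \cite{KS}.

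The proof does not use the explicit form of the difference equations. We check the duality directly for the single vacuum $\lambda=(1^N)$, and then show that an equation obeyed by one block is obeyed by all of them. The inputs from the literature are Smirnov's rationality theorem \cite{Smirnov}, Okada's hook formula \cite{Okada} and standard identities for Macdonald polynomials. Each is stated where it is used.

\paragraph{Outline}
Section \ref{sec:background} recalls the blocks and their difference equation in $\zeta$. Section \ref{sec:formal} proves the formal identity. Section \ref{sec:analytic} constructs the transition matrix and relates it to stable envelopes. The symmetric function computations are in appendix \ref{app:sym}, and the analysis of the poles of the vortex sum is in appendix \ref{app:poles}.

\section{Background}\label{sec:background}

\paragraph{Vacua and fugacities}
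The massive vacua are labelled by Young diagrams $\lambda$ with $N$ boxes. We write $r$ for their number. A box $s=(i,j)$ has arm length $a(s)=\lambda_i-j$, leg length $l(s)=\lambda^\vee_j-i$ and hook length $h(s)=a(s)+l(s)+1$. We set
\begin{equation}
c_\lambda=\sum_{(i,j)\in\lambda}(j-i),\qquad h_\lambda=\sum_{s\in\lambda}h(s)=\sum_{(i,j)\in\lambda}(i+j-1).
\end{equation}
A reverse plane partition $\pi\in\mathrm{RPP}(\lambda)$ is a filling of $\lambda$ by integers $\pi_s\ge0$ that weakly increase along rows and down columns. Following \cite{CDZ} we put $u=t^{1/2}q^{1/4}$ and $v=t^{-1/2}q^{1/4}$. We also use
\begin{equation}
\hbar=u^2,\quad \tau=v^2,\quad t_1=zu,\quad t_2=z^{-1}u,\quad t_3=\zeta v,\quad w_{(i,j)}=t_1^{i-1}t_2^{j-1},
\end{equation}
so that $q=\hbar\tau$ and $\hbar=t_1t_2$. For $e\in\mathbb Z$ define
\begin{equation}
f(x)=\frac{(\tau x;q)_\infty}{(x;q)_\infty},\qquad \{x\}_e=\frac{f(q^ex)}{f(x)}=\frac{(x;q)_e}{(\tau x;q)_e}.
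\end{equation}
These symbols obey the reflection formula
\begin{equation}\label{eq:reflect}
\{x\}_{-e}=\tau^e\{\hbar/x\}_e .
\end{equation}

\paragraph{The hemisphere partition function}
The block computed in section 3.1 of \cite{CDZ} is $\cZ_\lambda=e^{\phi_\lambda}\cI_\lambda$, with half index $\cI_\lambda=\Phi_\lambda(z)V_\lambda(z,\zeta)$. The classical, 1-loop and vortex contributions are
\begin{align}
\phi_\lambda\log q&=-c_\lambda(\log z\log\zeta+\log u\log v)+h_\lambda(\log v\log z+\log u\log\zeta),\\
\Phi_\lambda&=\prod_{s\in\lambda}f(m_s),\qquad m_s=z^{h(s)}u^{l(s)-a(s)+1},\label{eq:oneloop}\\
V_\lambda&=\sum_{\pi\in\mathrm{RPP}(\lambda)}\Big(\frac{\zeta}{v}\Big)^{|\pi|}\prod_{s\in\lambda}\{w_s^{-1}\}_{-\pi_s}\prod_{s\ne s'}\frac{\{t_1w_s/w_{s'}\}_{\pi_s-\pi_{s'}}}{\{w_s/w_{s'}\}_{\pi_s-\pi_{s'}}}.\label{eq:vortex}
\end{align}
In \eqref{eq:vortex} the symbol $\{1\}_e$ occurs only with $e\le0$, and $\{\hbar\}_e$ only with $e\geq 0$. Every factor is therefore a non-zero rational function. It is also regular at $z=0$. Hence $\cI_\lambda$ defines an element of $\K[[z,\zeta]]$, where $\K=\mathbb Q(u,v)$.

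\paragraph{3d mirror symmetry}
A tilde denotes the image under the mirror map
\begin{equation}
z\leftrightarrow\zeta,\qquad u\leftrightarrow v .
\end{equation}
This map fixes $q$ and $\phi_\lambda$, inverts $t$, and exchanges $\hbar\leftrightarrow\tau$ and $t_1\leftrightarrow t_3$. Let $D_z$ and $D_\zeta$ be the shifts $z\to qz$ and $\zeta\to q\zeta$. Then
\begin{equation}\label{eq:mult}
D_\zeta e^{\phi_\lambda}=z^{-c_\lambda}u^{h_\lambda}e^{\phi_\lambda},\qquad D_ze^{\phi_\lambda}=\zeta^{-c_\lambda}v^{h_\lambda}e^{\phi_\lambda}.
\end{equation}
At $z=0$ the vortex sum becomes the mirror 1-loop factor:
\begin{equation}\label{eq:hook}
\cI_\lambda(0,\zeta)=V_\lambda(0,\zeta)=\tilde\Phi_\lambda(\zeta).
\end{equation}
This is the product formula of Dinkins and Smirnov \cite{DS1,DS2}. Appendix \ref{app:hook} derives it in the present normalisation.

\paragraph{The difference equation}
Let $V^{(j)}_\lambda$ be the sum \eqref{eq:vortex} with $\prod_s(w_sq^{\pi_s})^j$ inserted. The vector $V^{(j)}$ is the bare quasimap vertex of $\Hilb$ in the fixed point basis, with a power of the tautological line bundle as descendent. We use two facts about it.
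\begin{itemize}
\item There is an invertible $r\times r$ matrix $\Psi$ of power series in $\zeta$, independent of the descendent, such that $\Psi V^{(j)}$ is the capped vertex \cite[section 7.4]{Okounkov}.
\item The capped descendent vertex of $\Hilb$ is a rational function of $\zeta$, $q$ and the equivariant parameters \cite{Smirnov}.
\end{itemize}
It follows that $V^{(0)},\dots,V^{(r)}$ are linearly dependent over $\K(z,\zeta)$.\footnote{This conclusion does not depend on conventions. Rescaling $\zeta$ or adjoining square roots of parameters does not affect it. Dualising the tautological bundle sends $j\to-j$, which is compensated by applying $D_\zeta^r$.} Since $z^{-c_\lambda}u^{h_\lambda}=u^N\prod_sw_s$, we have $D_\zeta^j\cZ_\lambda=u^{Nj}e^{\phi_\lambda}\Phi_\lambda V_\lambda^{(j)}$. So there is an operator
\begin{equation}\label{eq:L}
L=\sum_{j=0}^rL_j(z,\zeta)D_\zeta^j,\qquad L\cZ_\lambda=0\quad\text{for all }\lambda,
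\end{equation}
whose coefficients $L_j\in\K[z,\zeta]$ are not all divisible by $\zeta$. Compare \cite[theorem 8.3.18]{Okounkov}. Its mirror image $\tilde L=\sum_j\tilde L_jD_z^j$ annihilates every $\tilde\cZ_\lambda$.

\section{Self-Duality of the Half Index}\label{sec:formal}

In this section all series are formal.

\begin{theorem}\label{thm:formal}
For every partition $\lambda$ we have $\cI_\lambda=\tilde\cI_\lambda$ in $\K[[z,\zeta]]$.
\end{theorem}

As an illustration take $\lambda=(2)$, and put $A_k=(\tau;q)_k/(q;q)_k$ and $B_k=(\hbar;q)_k/(q;q)_k$. The coefficient of $t_1^2t_3$ comes from $\pi=(0,1)$, and that of $t_1t_3^2$ from $\pi=(0,2)$ and $(1,1)$. They are
\begin{equation}
B_1\Big(A_2+\frac{A_1}{\hbar}-\frac{1-q}{q}A_1^2\Big)\qquad\text{and}\qquad A_1\Big(B_2+\frac{B_1}{\tau}-\frac{1-q}{q}B_1^2\Big),
\end{equation}
and the mirror map exchanges them.

\paragraph{Casoratians}
Write $e^{\phi_\lambda}=\alpha^{c_\lambda}\beta^{h_\lambda}$ and treat $\alpha,\beta$ as indeterminates, with shifts given by \eqref{eq:mult}. We work in the field $\mathrm{Frac}(\K[[z,\zeta]])(\alpha,\beta)$. Its $D_\zeta$-invariant subfield is $\K((z))$. Indeed, write an invariant as a reduced ratio of Laurent polynomials in $\alpha,\beta$ whose denominator has constant term one. Both polynomials are then invariant. The coefficient $b$ of $\alpha^c\beta^h$ obeys $D_\zeta b=z^cu^{-h}b$, which has a non-zero solution only if $z^cu^{-h}\in q^{\mathbb Z}$, that is, if $c=h=0$. Likewise the $D_z$-invariant subfield is $\K((\zeta))$.

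We use a standard fact about a field with an automorphism $D$. Elements $y_1,\dots,y_k$ are linearly independent over the invariant subfield if and only if their Casoratian $\det(D^{j-1}y_i)$ is non-zero. In particular, a non-zero operator of order at most $k$ has at most $k$ independent solutions.

\subsection{Common difference equations}

The following two lemmas are the core of the argument. They are proved in appendices \ref{app:column} and \ref{app:poles}.

\begin{lemma}\label{lem:column}
For the column vacuum, $\cI_{(1^N)}=\tilde\cI_{(1^N)}$.
\end{lemma}

\begin{lemma}\label{lem:ann}
Let $P$ be a polynomial in $D_z$ and $D_\zeta$ with coefficients in $\K[z]((\zeta))$. If $P$ annihilates one block $\cZ_\lambda$, it annihilates all $r$ of them.
\end{lemma}

By lemma \ref{lem:column}, $\tilde L$ annihilates $\cZ_{(1^N)}$. By lemma \ref{lem:ann} it annihilates every $\cZ_\lambda$. Together with the mirror statement this gives
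\begin{equation}\label{eq:common}
L\cZ_\lambda=\tilde L\cZ_\lambda=L\tilde\cZ_\lambda=\tilde L\tilde\cZ_\lambda=0\qquad\text{for all }\lambda .
\end{equation}
It remains to compare the two families of solutions. Leading exponents are not enough for this, since different vacua, such as $(4,1,1)$ and $(3,3)$, can have the same $\phi_\lambda$.

\subsection{Linear independence}

Let $\mathcal W_\lambda=e^{\phi_\lambda}\tilde\Phi_\lambda(\zeta)\,\K(\zeta)((z))$. This space contains $\tilde\cZ_\lambda$ and is preserved by both shifts.

\begin{lemma}\label{lem:indep}
\begin{enumerate}
\item[(i)] The $\tilde\Phi_\lambda$ are linearly independent over $\K(\zeta)$. Hence the sum of the $\mathcal W_\lambda$ is direct.
\item[(ii)] Each of the families $\{\cZ_\lambda\}$ and $\{\tilde\cZ_\lambda\}$ is linearly independent over $\K((z))$, and also over $\K((\zeta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
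(i) Take a relation $\sum y_\lambda=0$, with $0\neq y_\lambda\in\K(\zeta)\tilde\Phi_\lambda$, having the fewest terms. The ratios $D_\zeta y_\lambda/y_\lambda$ are rational, so by minimality they coincide. Then $y_\lambda/y_\mu$ is constant, and $\tilde\Phi_\lambda/\tilde\Phi_\mu$ is rational for some $\lambda\ne\mu$.

Since $\hbar=qv^{-2}$, this ratio is a rational function times $\prod_{h,e}(\zeta^hv^e;q)_\infty^{n_{h,e}}$, where
\begin{equation}
\sum_{h,e}n_{h,e}\zeta^hv^e=(v^{-2}-1)\Big(\sum_{s\in\lambda}\tilde m_s-\sum_{s\in\mu}\tilde m_s\Big).
\end{equation}
The right side is non-zero, because $\tilde m_s$ determines $a(s)$ and $\lambda$ has exactly $\lambda^\vee_{a+1}$ boxes of arm length $a$. Choose $n_{h,e}\ne0$ with $h$ maximal. Give $u,v$ algebraically independent values with $|q|<1$. For $k>0$ coprime to $h$, let $\zeta$ solve $\zeta^hv^eq^k=1$. If also $\zeta^{h'}v^{e'}q^{k'}=1$ with $0<h'\le h$, then $kh'=k'h$ and $eh'=e'h$, so $(h',e')=(h,e)$. The ratio therefore has infinitely many zeros or poles, a contradiction.

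(ii) The $\tilde\cZ_\lambda$ are independent over $\K((z))$ by (i). A relation among the $\cZ_\lambda$ gives one among the $\cI_\lambda$. Scale its coefficients to lie in $\K[[z]]$, not all vanishing at $z=0$. Setting $z=0$ and using \eqref{eq:hook} then contradicts (i). The mirror map gives the statements over $\K((\zeta))$.
\end{proof}

\begin{lemma}\label{lem:rigid}
The $r^2$ elements $y_{i\mu}=\tilde L_i\,D_z^i\tilde\cZ_\mu$, with $1\le i\le r$, are linearly independent over $\K((z))$.
\end{lemma}

\begin{proof}
We first show that no $L_j$ vanishes. By lemma \ref{lem:indep}, Gaussian elimination among the $\cZ_\lambda$ with equal $\phi_\lambda$ gives $r$ solutions of $L$ of the form $\alpha^c\beta^h\zeta^k(1+O(\zeta))$, with distinct triples $(c,h,k)$. The $r$ distinct monomials $z^{-c}u^hq^k$ are roots of the non-zero polynomial $\sum_jL_j(z,0)X^j$. Its coefficients are thus proportional to elementary symmetric functions of these monomials, and none of those is zero. So $L_j\ne0$ and $\tilde L_j\ne0$ for all $j$.

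Since $y_{i\mu}\in\mathcal W_\mu$, it suffices to consider a relation $\sum_ib_i(z)y_{i\mu}=0$ with $\mu$ fixed. It says that $P=\sum_{i=1}^rb_i\tilde L_iD_z^i$ annihilates $\tilde\cZ_\mu$. The coefficients of $P$ lie in $\K[\zeta]((z))$, so by the mirror image of lemma \ref{lem:ann}, $P$ annihilates every $\tilde\cZ_\nu$. Then $PD_z^{-1}$ has order less than $r$, and has $r$ solutions $D_z\tilde\cZ_\nu$ that are independent over $\K((\zeta))$. Hence $P=0$ and all $b_i$ vanish.
\end{proof}

\subsection{Proof of the formal identity}

By \eqref{eq:common} and lemma \ref{lem:indep}, the $\tilde\cZ_\mu$ form a basis of solutions of $L$. Therefore
\begin{equation}\label{eq:expand}
\cZ_\lambda=\sum_\mu E_{\lambda\mu}\tilde\cZ_\mu,\qquad D_\zeta E_{\lambda\mu}=E_{\lambda\mu}.
\end{equation}
Apply $\tilde L$ and subtract $\sum_\mu E_{\lambda\mu}\tilde L\tilde\cZ_\mu=0$. This gives
\begin{equation}\label{eq:rigid}
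\sum_\mu\sum_{i=1}^r\big(D_z^iE_{\lambda\mu}-E_{\lambda\mu}\big)\,y_{i\mu}=0 .
\end{equation}
Lemma \ref{lem:rigid} forces $D_zE_{\lambda\mu}=E_{\lambda\mu}$, so $E_{\lambda\mu}\in\K$. The coefficient of $e^{\phi_\lambda}$ in \eqref{eq:expand} now reads
\begin{equation}
\cI_\lambda=\sum_{\mu:\,\phi_\mu=\phi_\lambda}E_{\lambda\mu}\tilde\cI_\mu .
\end{equation}
At $z=0$ this becomes $\tilde\Phi_\lambda=\sum E_{\lambda\mu}\tilde\Phi_\mu$, by \eqref{eq:hook}. Lemma \ref{lem:indep}(i) gives $E_{\lambda\mu}=\delta_{\lambda\mu}$ in this sum, which proves theorem \ref{thm:formal}. \qed

\section{Mirror Transformation of the Blocks}\label{sec:analytic}

We now regard the blocks as functions. Fix complex numbers $u,v$, algebraically independent over $\mathbb Q$, with $|q|<1$. Choose logarithms with $\log q=2\log u+2\log v$. The series $V_\lambda$ is summed in $\zeta$ with its exact rational coefficients, and $\tilde V_\lambda$ is summed in $z$. For $\lambda\ne(1^N)$, appendix \ref{app:poles} exhibits poles of the coefficients of $V_\lambda$ that accumulate at $z=0$. This is why theorem \ref{thm:formal} acquires correction terms.

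\begin{theorem}\label{thm:analytic}
The half indices $\cI_\lambda$ and $\tilde\cI_\lambda$ continue to meromorphic functions on $(\mathbb C^\times)^2$. There is a matrix $S$ of meromorphic functions on $(\mathbb C^\times)^2$ such that
\begin{equation}\label{eq:main}
\tilde\cI_\lambda=\sum_\mu S_{\lambda\mu}\,\cI_\mu ,
\end{equation}
with the following properties.
\begin{enumerate}
\item[(a)] $e^{\phi_\lambda-\phi_\mu}S_{\lambda\mu}$ is invariant under both $D_z$ and $D_\zeta$.
\item[(b)] $S_{\lambda\mu}=\delta_{\lambda\mu}$ whenever $c_\mu\ge c_\lambda$.
\item[(c)] $S\tilde S=1$.
\item[(d)] $S$ is the only meromorphic matrix obeying (a) and (b) for which $\sum_\mu S_{\lambda\mu}\cI_\mu$ is holomorphic in a punctured neighbourhood of $z=0$, for generic small $\zeta$.
\end{enumerate}
\end{theorem}

\subsection{Convergence and asymptotics}

Let $\Sigma\subset\mathbb C^\times$ be the set of $z$ at which $x$ or $\tau x$ lies in $q^{\mathbb Z}$, for one of the $z$-dependent arguments $x$ in \eqref{eq:oneloop} and \eqref{eq:vortex}. It is a finite union of $q^{\mathbb Z}$-orbits.

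There are at most $(d+1)^N$ terms in \eqref{eq:vortex} with $|\pi|=d$. Each is $(\zeta/v)^d$ times at most $2N^2d$ factors $[(1-q^kx)/(1-q^k\tau x)]^{\pm1}$ with $|k|\le d$. These factors have finite non-zero limits as $q^kx\to0,\infty$. So, given a compact set $U\subset\mathbb C^\times\setminus\Sigma$, there are $C,\epsilon>0$ such that
\begin{equation}\label{eq:bound}
\big|[\zeta^d]V_\lambda\big|\le C^d\qquad\text{for }z\in q^{\mathbb Z}U\quad\text{and for }|z|\le\epsilon_d:=\epsilon|q|^d .
\end{equation}
At a point $z_0\in\Sigma$ each term has a pole of order at most $2N^2$. After multiplication by $(z-z_0)^{2N^2}$, the bound extends across $z_0$ by the maximum principle. Thus $\cI_\lambda$ is meromorphic near $\mathbb C^\times\times\{0\}$. Equation \eqref{eq:L} expresses its value at $\zeta$ through its values at $q\zeta,\dots,q^r\zeta$, and so continues it to all $\zeta$.

The mirror statements hold for $\tilde\cI_\lambda$. In particular it is holomorphic at $z=0$ for generic $\zeta$. The equations \eqref{eq:common} hold for these functions, because they hold coefficient by coefficient in the convergent expansions.

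\begin{lemma}\label{lem:asym}
Fix $K\geq 1$ and $U$ as above. For $z\in U$ and generic sufficiently small $\zeta$,
\begin{equation}
\cI_\lambda(q^nz,\zeta)-\tilde\cI_\lambda(q^nz,\zeta)=O(|q|^{nK})\qquad\text{as }n\to+\infty .
\end{equation}
\end{lemma}

\begin{proof}
At the point $z'=q^nz$, the function $[\zeta^d]V_\lambda$ differs from its Taylor polynomial of degree $K-1$ by at most $(K+1)C^d(2|z'|/\epsilon_d)^K$. For $|z'|\le\epsilon_d/2$ this follows from Cauchy's estimates. For larger $|z'|$, use \eqref{eq:bound} and Cauchy's estimates to bound the function and each Taylor term separately.

These errors are summable against $\zeta^d$ when $|\zeta|<|q|^K/C$. Since $\Phi_\lambda$ is holomorphic at $z=0$, the value $\cI_\lambda(z',\zeta)$ agrees up to $O(|z'|^K)$ with the part of its formal series of degree less than $K$ in $z'$. The same holds for $\tilde\cI_\lambda$, which is holomorphic at $z=0$. The two truncations are equal by theorem \ref{thm:formal}.
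\end{proof}

\subsection{The transition matrix}

We now prove theorem \ref{thm:analytic}, working in the field of meromorphic functions of $(\log z,\log\zeta)\in\mathbb C^2$.

\paragraph{Ellipticity}
By lemmas \ref{lem:indep} and \ref{lem:rigid}, the $D_\zeta$-Casoratians of the families $\{\tilde\cZ_\mu\}$ and $\{y_{i\mu}\}$ are formally non-zero. Each is a product of factors $e^{\phi_\mu}\tilde\Phi_\mu$ and an element of $\K(\zeta)((z))$ that converges for generic $\zeta$ and small $z$. So they are also non-zero as functions.

Equations \eqref{eq:expand} and \eqref{eq:rigid} therefore hold for a matrix $E$ of $D_\zeta$-invariant meromorphic functions, and they again imply $D_zE=E$. Put $\tilde S_{\lambda\mu}=e^{\phi_\mu-\phi_\lambda}E_{\lambda\mu}$, so that $\cI=\tilde S\tilde\cI$. Shifting $\zeta$ gives the linear system
\begin{equation}\label{eq:cramer}
(z^{-c_\lambda}u^{h_\lambda})^j\,\cI_\lambda(z,q^j\zeta)=\sum_\mu\tilde S_{\lambda\mu}\,(z^{-c_\mu}u^{h_\mu})^j\,\tilde\cI_\mu(z,q^j\zeta),\qquad 0\le j<r .
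\end{equation}
By Cramer's rule, $\tilde S$ is single valued and meromorphic on $(\mathbb C^\times)^2$. Its mirror image $S$ obeys \eqref{eq:main} and (a). Property (c) follows from $\tilde\cI=S\tilde S\tilde\cI$, since an expansion in the $\tilde\cZ_\mu$ with $D_\zeta$-invariant coefficients is unique.

\paragraph{Triangularity}
It suffices to prove (b) for $\tilde S$. Fix $\lambda$, and set $\Delta_\mu=\tilde S_{\lambda\mu}-\delta_{\lambda\mu}$ and $\rho_\mu=\zeta^{c_\lambda-c_\mu}v^{h_\mu-h_\lambda}$. Then $D_z\Delta_\mu=\rho_\mu\Delta_\mu$, and lemma \ref{lem:asym} gives
\begin{equation}\label{eq:growth}
\sum_\mu\Delta_\mu(z,\zeta)\,\rho_\mu^n\,\tilde\cI_\mu(q^nz,\zeta)=O(|q|^{nK}).
\end{equation}
Choose $K$ with $|q|^K<|v|^{h_\mu-h_\lambda}$ for all $\mu$. Work on a small open set, with $|\zeta|<1$ and away from all poles, where \eqref{eq:growth} holds. Shrink it so that the ordering of the $|\rho_\mu|$ is constant and distinct $\phi_\mu$ give distinct $\rho_\mu$.

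Suppose that $\Delta_\mu\not\equiv0$ for some $\mu$ with $c_\mu\ge c_\lambda$. Among all $\nu$ with $\Delta_\nu\not\equiv0$, pick one with $|\rho_\nu|$ maximal. Then $|\rho_\nu|>|q|^K$. Divide \eqref{eq:growth} by $\rho_\nu^n$ and take the Ces\`aro limit in $n$. Since $\tilde\cI_\mu(q^nz,\zeta)\to\tilde\Phi_\mu(\zeta)$, we obtain
\begin{equation}
\sum_{\mu:\,\phi_\mu=\phi_\nu}\Delta_\mu\tilde\Phi_\mu=0
\end{equation}
on the open set, and hence everywhere. The $\Delta_\mu$ in this sum have a common multiplier under $D_\zeta$. The Casoratian of the $\tilde\Phi_\mu$ is non-zero by lemma \ref{lem:indep}(i). So $\Delta_\nu\equiv0$, a contradiction.

\paragraph{Uniqueness}
The matrix $S$ has the regularity required in (d), by \eqref{eq:main}. Let $S'$ be another such matrix. Then $G=S'\tilde S$ obeys (a) and (b), and $G\tilde\cI=S'\cI$ is holomorphic for small $z\ne0$. Solve for $G$ as in \eqref{eq:cramer}. For generic $\zeta$ the determinant is a non-zero function of $z$, meromorphic at $z=0$. So $G$ is holomorphic for small $z\ne0$, and by (a) on all of $\mathbb C^\times$.

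For $c_\mu<c_\lambda$ we have $G_{\lambda\mu}(qz)=\rho_\mu G_{\lambda\mu}(z)$, with $\rho_\mu\notin q^{\mathbb Z}$ for generic $\zeta$. Every Laurent coefficient of $G_{\lambda\mu}$ must then vanish. Hence $G=1$ and $S'=S$. This completes the proof of theorem \ref{thm:analytic}. \qed

\subsection{Interpretation as an elliptic stable envelope}

The tangent character of $\Hilb$ at $\mu$ is $T_\mu=\sum_{s\in\mu}(m_s+\hbar/m_s)$ \cite{Nakajima}. Let $\Stab(\lambda)|_\mu$ be the restriction matrix of the elliptic stable envelopes for the chamber $z\to0$. It vanishes unless $\mu\le\lambda$ in the dominance order, and $\mu<\lambda$ implies $c_\mu<c_\lambda$. Its diagonal entries are $\prod_{s\in\mu}\theta(\hbar/m_s)$, where $\theta(x)=(x;q)_\infty(q/x;q)_\infty$.

The pole subtraction theorem \cite[theorem 5]{AO} states that the combinations\footnote{The K\"ahler parameter of the stable envelope is shifted as prescribed in \cite{AO}. We absorb into $\Stab$ the signs and monomials coming from the polarisation and the convention for $\theta$.}
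\begin{equation}\label{eq:AO}
\sum_\mu\frac{\Stab(\lambda)|_\mu}{\prod_{s\in\mu}(m_s;q)_\infty(\hbar/m_s;q)_\infty}\,V_\mu=\sum_\mu\frac{\Stab(\lambda)|_\mu}{\Stab(\mu)|_\mu}\,\cI_\mu
\end{equation}
have no poles in a punctured neighbourhood of $z=0$. Moreover, once the classical factors are restored, the coefficients are $q$-periodic in $z$ and $\zeta$, so that the combinations solve the same difference equations as the blocks. These are the hypotheses of theorem \ref{thm:analytic}(d). Therefore
\begin{equation}\label{eq:stab}
S_{\lambda\mu}=\frac{\Stab(\lambda)|_\mu}{\Stab(\mu)|_\mu}.
\end{equation}
Smirnov's formula \cite{SmirnovEll} expresses the right side as an explicit finite sum of ratios of theta functions.

With \eqref{eq:stab}, equation \eqref{eq:main} is the mirror symmetry conjecture for the vertex function of $\Hilb$. Property (c) says that the mirror map inverts the normalised stable envelope matrix:
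\begin{equation}
S(\zeta,z;q,t^{-1})=S(z,\zeta;q,t)^{-1}.
\end{equation}
The inverse of a stable envelope is the transposed envelope of the opposite chamber \cite{AO}, so this is the mirror self-symmetry of the elliptic stable envelopes of the Hilbert scheme.

\section{Outlook}

We have found the mirror transformation of all the blocks of the one-flavour ADHM theory. We close with two questions that are not settled here.

\paragraph{Adding flavours}
With $p>1$ flavours the mirror is a necklace quiver. The same strategy would require one self-dual pair of blocks, together with a version of lemma \ref{lem:ann} for coloured Young diagrams and several FI parameters. Such an extension would bear on the crepant resolution conjecture for sheaf counting \cite{Liu}.

\paragraph{Triality}
The vortex sum is the one-leg K-theoretic PT vertex. In its M-theory interpretation \cite{NO}, the four planes transverse to the membranes have weights $t_1,t_2,t_3$ and $t_4=v/\zeta$, with product $q$. Theorem \ref{thm:analytic} describes the exchange $(t_1,t_2)\leftrightarrow(t_3,t_4)$. It would be interesting to find the action on blocks of permutations that mix the two pairs.

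\appendix

\section{Symmetric Function Methods}\label{app:sym}

\subsection{The vortex sum at $z=0$}\label{app:hook}

Extend $\pi$ by zero to boxes with a non-positive coordinate, and define
\begin{equation}
W(\pi)=\prod_{(i,j)\in\lambda}\prod_{m\ge0}\frac{\{\hbar^{m+1}\}_{\pi_{ij}-\pi_{i-m,j-m-1}}\,\{\hbar^{m+1}\}_{\pi_{ij}-\pi_{i-m-1,j-m}}}{\{\hbar^{m+1}\}_{\pi_{ij}-\pi_{i-m,j-m}}\,\{\hbar^{m+1}\}_{\pi_{ij}-\pi_{i-m-1,j-m-1}}}.
\end{equation}
Attach a variable $\xi_\gamma$ to each diagonal $\gamma=i-j$, and let $\xi[s]$ be the product of these variables over the hook of $s$. Okada's theorem \cite{Okada} states that
\begin{equation}\label{eq:okada}
\sum_{\pi\in\mathrm{RPP}(\lambda)}W(\pi)\prod_{(i,j)\in\lambda}\xi_{i-j}^{\pi_{ij}}=\prod_{s\in\lambda}\frac{(\hbar\,\xi[s];q)_\infty}{(\xi[s];q)_\infty}.
\end{equation}

Order monomials $z^gu^e$ lexicographically in $(g,e)$. Apply \eqref{eq:reflect} to each symbol in \eqref{eq:vortex} whose argument is $\preceq1$. All $z$-dependent symbols then tend to one as $z\to0$. The remaining symbols multiply to $W(\pi)$. Indeed, pairs of boxes give the factors of $W$ in which both boxes lie in $\lambda$. The other factors of $W$ cancel down to $\prod_i\{\hbar^i\}_{\pi_{ii}}$, which comes from the symbols $\{w_s^{-1}\}_{-\pi_s}$.

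The reflections produce a factor $\prod_s\tau^{e_s\pi_s}$, where
\begin{equation}
e_s=\mathbf 1_{w_s\succeq1}+\#\{s':w_s\preceq w_{s'}\prec t_1w_s\}-\#\{s':t_1^{-1}w_s\prec w_{s'}\preceq w_s\}.
\end{equation}
Let $n_\gamma$ be the number of boxes on diagonal $\gamma$. For $s=(i,j)$ on that diagonal, the two counts are $n_\gamma-\min(i,j)+\min(i+1,j)$ and $n_{\gamma-1}+\min(i,j)-\min(i-1,j)$. Hence $e_s=R_\gamma-R_{\gamma-1}$, where $R_\gamma=n_\gamma+\max(\gamma,0)$.

The hook of $(i,j)$ covers the diagonals from $i-\lambda_i$ to $\lambda_j^\vee-j$. The sum of the exponents over it telescopes to $R_{\lambda^\vee_j-j}-R_{i-\lambda_i-1}=\lambda_j^\vee-(i-1)=l(s)+1$. So $V_\lambda(0,\zeta)$ is \eqref{eq:okada} with $\xi[s]=(\zeta/v)^{h(s)}\tau^{l(s)+1}=\tilde m_s$. This is \eqref{eq:hook}.

\subsection{The column vacuum}\label{app:column}

We prove lemma \ref{lem:column} by evaluating a Neumann half index in two ways. The relation of this integral to the column block appears in \cite{CHK}, and Macdonald expansions of similar integrals are used in \cite{CDZ}.

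Let $g(x)=f(\hbar x)$ and $x_j=t_1^{j-1}q^{\pi_j}$. Then
\begin{equation}\label{eq:col}
\cI_{(1^N)}=\sum_{0\le\pi_1\le\dots\le\pi_N}t_3^{|\pi|}\prod_jg(x_j)\prod_{i\le j}\frac{f(t_1x_j/x_i)}{g(x_j/x_i)}\prod_{i<j}\frac{g\big(x_j/(t_1x_i)\big)}{f(x_j/x_i)}.
\end{equation}
Indeed, the term $\pi=0$ telescopes to $\prod_{k=1}^Nf(t_1^k)=\Phi_{(1^N)}$, and the ratio of a general term to this one matches \eqref{eq:vortex} by \eqref{eq:reflect}.

The factors of the products in \eqref{eq:col} that do not depend on $t_1$ combine to $\prod_j\{\hbar\}_{\pi_j-\pi_{j-1}}$, with $\pi_0=0$. Every other argument is a positive power of $t_1$ times a non-negative power of $q$. So for $0<q<1$ and any $\tau\neq0$ the sum is holomorphic near $t_1=t_3=0$, and its Taylor coefficients are Laurent polynomials in $\tau$ over $\mathbb Q(q)$. The same holds for its mirror image. It thus suffices to prove the lemma for $\tau=q^\kappa$ with $\kappa=1,2,\dots$. By the identity theorem we may also take $t_3=\tau q^n$ with $n$ a large integer.

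For these values $f(x)=1/(x;q)_\kappa$. Take $t_1$ small, with $0<|t_1|<q^\kappa/2$, and define
\begin{equation}
J_n=\frac1{N!}\oint_{|x_a|=2}\prod_{a=1}^N\frac{dx_a}{2\pi ix_a}\,x_a^nf(1/x_a)\;\frac{\prod_{a,b}f(t_1x_a/x_b)}{\prod_{a\ne b}f(x_a/x_b)}.
\end{equation}

\paragraph{Evaluation by residues}
Put $x_0=1/t_1$. Suppose that $x_1,\dots,x_j$ have been fixed at poles $x_i=t_1x_{i-1}q^{e_i}$ with $0\le e_i<\kappa$. Each remaining variable $x$ then carries the factor
\begin{equation}
x^nf(t_1x_j/x)\prod_{i=1}^j\frac{f(t_1x_{i-1}/x)\,f(t_1x/x_i)}{f(x_i/x)\,f(x/x_i)} .
\end{equation}
It lies on the circle $|x|=q^\kappa|t_1x_{j-1}|$, or on $|x|=2$ if $j=0$. The factor vanishes at $x=0$. Its only poles inside the circle are simple poles at $x=t_1x_jq^e$ with $0\le e<\kappa$.

Rescale the remaining variables together to the circle $|x|=2|t_1x_j|$. Then move them one at a time to $|x|=q^\kappa|t_1x_j|$. The factors coupling them have no poles in this annulus, by the bound on $t_1$. Two variables cannot both contribute a residue, because $(y;q)_\kappa(1/y;q)_\kappa$ vanishes at $y=q^e$ for $|e|<\kappa$. The term with no residue vanishes when all the circles are shrunk to zero. So exactly one more variable is fixed, and the procedure continues. The choices of variable cancel the $1/N!$.

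Thus $J_n$ is the sum of residues at $x_j=t_1^{j-1}q^{\pi_j}$ with $0\le\pi_j-\pi_{j-1}<\kappa$. At $\pi=0$ each of the $N$ poles contributes $1/(q;q)_{\kappa-1}$, and the other factors telescope to $t_1^{n\binom N2}\Phi_{(1^N)}$. The ratio of a general residue to this one is the summand of \eqref{eq:vortex} with $\zeta/v=q^n$. That summand vanishes if some $\pi_j-\pi_{j-1}\ge\kappa$, since $\hbar=q^{1-\kappa}$. Therefore
\begin{equation}\label{eq:J1}
J_n=(q;q)_{\kappa-1}^{-N}\,t_1^{n\binom N2}\,\cI_{(1^N)}\big|_{t_3=\tau q^n}.
\end{equation}

\paragraph{Evaluation by Macdonald polynomials}
Let $P_\mu,Q_\mu$ be the Macdonald polynomials in $N$ variables with parameters $(q,\tau)$. Let $\langle\,,\rangle$ be the torus scalar product with weight $\frac1{N!}\prod_{a\ne b}f(x_a/x_b)^{-1}$. Put $\tilde g(y)=\tilde f(\tau y)=(qy;q)_\infty/(\tau y;q)_\infty$. We use the Cauchy, Pieri and norm formulas \cite[VI.4, VI.6, VI.9]{Macdonald}:
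\begin{gather}
\prod_{a,b}f(x_ay_b)=\sum_\mu Q_\mu(x)P_\mu(y),\qquad P_\mu(y)\prod_af(y_a)=\sum_\nu\varphi_{\nu/\mu}P_\nu(y),\\
\varphi_{\nu/\mu}=\prod_{1\le i\le j\le N}\frac{\tilde g(q^{\nu_i-\mu_j}\tau^{j-i})\,\tilde g(q^{\mu_i-\nu_{j+1}}\tau^{j-i})}{\tilde g(q^{\nu_i-\nu_j}\tau^{j-i})\,\tilde g(q^{\mu_i-\mu_{j+1}}\tau^{j-i})},\qquad
\langle Q_\mu,P_\nu\rangle=\delta_{\mu\nu}\prod_{i=1}^N\frac{\tilde g(q^{\mu_i}\tau^{N-i})}{\tilde g(1)}.
\end{gather}
In the Pieri formula $\nu/\mu$ runs over horizontal strips, and $\mu_{N+1}=\nu_{N+1}=0$. Both expansions converge uniformly on the contour of $J_n$. Since $P_{\mu+(n^N)}=(x_1\cdots x_N)^nP_\mu$, we find
\begin{equation}
J_n=\sum_\mu t_1^{|\mu|}\,\varphi_{(\mu+(n^N))/\mu}\,\langle Q_\mu,P_\mu\rangle .
\end{equation}
The strip condition is $\mu_i-\mu_{i+1}\ge n$ for $i<N$. So $\mu_{N+1-j}=\pi_j+n(j-1)$ with $0\le\pi_1\le\dots\le\pi_N$. Set $y_j=q^{\mu_{N+1-j}}\tau^{j-1}=t_3^{j-1}q^{\pi_j}$. Then $|\mu|=|\pi|+n\binom N2$ and
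\begin{equation}
\varphi_{(\mu+(n^N))/\mu}=\prod_{i\le j}\frac{\tilde f(t_3y_j/y_i)}{\tilde g(y_j/y_i)}\prod_{i<j}\frac{\tilde g\big(y_j/(t_3y_i)\big)}{\tilde f(y_j/y_i)},\qquad\langle Q_\mu,P_\mu\rangle=\prod_j\frac{\tilde g(y_j)}{(q;q)_{\kappa-1}}.
\end{equation}
These are the factors in the mirror image of \eqref{eq:col}. Hence \eqref{eq:J1} also holds with $\tilde\cI_{(1^N)}$ in place of $\cI_{(1^N)}$, which proves lemma \ref{lem:column}. \qed

\section{Poles of the Vortex Sum}\label{app:poles}

Here we prove lemma \ref{lem:ann}. The idea that residues of a fixed point series reproduce the series at other fixed points goes back to the recursion relations of Givental and Lee \cite{GL}. We isolate the residues that move a single box, and show that they are compatible with both shifts.

\subsection{Shifted blocks}

A bar inverts $q,t_1,t_2$. For a finite sum $\cE=\sum n_m\,m$ of monomials $m\ne1$ in these variables, with $n_m\in\mathbb Z$, put $\hat a[\cE]=\prod_m(m^{-1/2}-m^{1/2})^{-n_m}$. Then
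\begin{equation}\label{eq:ahat}
\{x\}_e=(-v)^{-e}\,\hat a\Big[\frac{G+\hbar\bar G}{1-q}\Big],\qquad G=(q^e-1)x,
\end{equation}
as one checks for $e=1$ and extends multiplicatively. Define
\begin{equation}
M_n=(1-q^nt_1)(1-q^{-n}t_2),\qquad\cT_n(X)=\bar X+\hbar X-M_nX\bar X .
\end{equation}
The tangent character is $T_\lambda=\cT_0(\sum_sw_s)=\sum_s(m_s+\hbar/m_s)$ \cite{Nakajima}. For $s=(i,j)$ let $\gamma_s=i-j$. Given $n$ and $\pi\in\mathrm{RPP}(\lambda)$, set
\begin{equation}
d_s=\pi_s+n\gamma_s,\qquad x_s=w_sq^{d_s},\qquad \cE_n(\lambda,\pi)=\frac{\cT_n(\sum_sx_s)-T_\lambda}{1-q}.
\end{equation}

By \eqref{eq:ahat}, the summand of \eqref{eq:vortex} is $(-\zeta)^{|\pi|}\hat a[\cE_0(\lambda,\pi)]$. Similarly,
\begin{equation}
\frac{D_z^n\Phi_\lambda}{\Phi_\lambda}=\prod_s\{m_s\}_{nh(s)}=(-v)^{-nh_\lambda}\,\hat a\Big[\frac{D_z^nT_\lambda-T_\lambda}{1-q}\Big].
\end{equation}
Combining these with \eqref{eq:mult} and $h_\lambda+c_\lambda\equiv N\pmod 2$ gives
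\begin{equation}\label{eq:shifted}
\frac{D_z^nD_\zeta^{n'}\cZ_\lambda}{e^{\phi_\lambda}\Phi_\lambda}=(-1)^{nN}\sum_{\pi\in\mathrm{RPP}(\lambda)}(-\zeta)^{\sum_sd_s}\Big(u^N\prod_sx_s\Big)^{n'}\hat a[\cE_n(\lambda,\pi)] .
\end{equation}
The character $\cE_n(\lambda,\pi)$ does not contain the monomial $1$, by the remark after \eqref{eq:vortex}. For $P$ as in lemma \ref{lem:ann} we write $F_\lambda=P\cZ_\lambda/(e^{\phi_\lambda}\Phi_\lambda)$, which lies in $\K(z)((\zeta))$.

\subsection{Moving a box}

A box is removable from, or addable to, a Young diagram if the result is again a Young diagram.

\begin{lemma}\label{lem:move}
Let $\delta\in\mathbb Z^2$ with $\delta_1\delta_2<0$, and suppose that $s+\delta\notin\lambda$ for every removable box $s$ of $\lambda$. Let $\mathcal S$ be the set of removable boxes for which $\mu_s=(\lambda\setminus s)\cup\{s+\delta\}$ is a Young diagram, and let $s_0\in\mathcal S$. If $F_\lambda=0$ and $F_{\mu_s}=0$ for all $s\in\mathcal S\setminus\{s_0\}$, then $F_{\mu_{s_0}}=0$.
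\end{lemma}

\begin{proof}
Fix $e\in\mathbb Z$ and let $k$ be a large prime. Below, $O(1)$ means bounded independently of $k$. Put $\omega=t_1^{\delta_1}t_2^{\delta_2}$ and $y=q^k/\omega$. Let $H_k$ be the hypersurface $y^{1/2}=1$ in the torus with coordinates $q^{1/2},t_1^{1/2},t_2^{1/2}$. It is a connected subtorus, and a monomial in $q,t_1,t_2$ is trivial on it only if it is a power of $y$. Since $\omega$ depends on $z$, the parameters $u,v$ stay algebraically independent on $H_k$. So the coefficients of $P$ have no pole along $H_k$. We compute the polar part of $[\zeta^{k+e}]F_\lambda$ there.

\emph{Which terms can be singular.} Only terms of \eqref{eq:shifted} with $|\pi|\le k+O(1)$ contribute. The powers of $q$ in $\cE_n(\lambda,\pi)$ are at most $\max_s\pi_s+O(1)$ in absolute value. Hence the only powers of $y$ that can occur are $y^{\pm1}$, and they require $\pi_s\ge k-O(1)$ for some box $s$. All other entries of $\pi$ are then $O(1)$, so $s$ is removable. Since $M_n=\hbar\bar M_n$,
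\begin{equation}\label{eq:split}
\cT_n\Big(\sum_{s'}x_{s'}\Big)=x_s^{-1}A+\hbar x_s\bar A+\dots,\qquad A=1-M_n\sum_{s'\ne s}x_{s'},
\end{equation}
where the omitted terms have $q$-degree $O(1)$.

\emph{The order of the pole.} Put $b=s+\delta$ and $p=d_s-k-n\gamma_b$. For $p\ge0$ let $\nu_p$ be the subdiagram of $\lambda\setminus s$ on which $\pi\le p$, and let
\begin{equation}\label{eq:corners}
A_p=1-M_0\sum_{s'\in\nu_p}w_{s'}=\sum_{s'\text{ addable to }\nu_p}w_{s'}\;-\;\hbar\sum_{s'\text{ removable from }\nu_p}w_{s'} .
\end{equation}
For $p<0$ put $A_p=0$.

The multiplicity of $y^{-1}$ in $\cE_n(\lambda,\pi)$ is the sum of the coefficients of $q^j\omega$ in \eqref{eq:split} over $j\le-k$. The multiplicity of $y$ is minus the sum of the coefficients of $q^j\omega^{-1}$ over $j>k$. These sums come from $x_s^{-1}A$ and $\hbar x_s\bar A$ respectively. The two multiplicities are therefore
\begin{equation}
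n_-=[w_b]\,A_p,\qquad n_+=-[\hbar w_b]\,A_{p-1}.
\end{equation}
By \eqref{eq:corners}, $n_+\le0$, because $b\notin\lambda$. Also $n_-\le1$, with equality exactly when $p\ge0$ and $b$ is addable to $\nu_p$. In that case $b$ has positive coordinates and lies outside $\lambda$. So $b+(1,1)$ is not addable to any subdiagram of $\lambda$, and $n_+=0$.

The term thus has at most a simple pole. It has one exactly when $s\in\mathcal S$ and the filling $\pi'$ of $\mu_s$, equal to $\pi$ on $\lambda\setminus s$ and to $p$ on $b$, is a reverse plane partition. Here $|\pi'|=O(1)$. Conversely, for large $k$ every $\pi'$ contributing to $[\zeta^e]F_{\mu_s}$ arises in this way, from $\pi_s=k+\pi'_b+n(\gamma_b-\gamma_s)$.

\emph{The residue.} On $H_k$ we have $x_s=w_bq^{d_s-k}$. So the variables $x$ attached to $(\lambda,\pi)$ and to $(\mu_s,\pi')$ coincide there, and the total degrees differ by $k$. Hence, on $H_k$,
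\begin{equation}
\cE_n(\lambda,\pi)-y^{-1}=\cE_n(\mu_s,\pi')+\mathcal C_{s,k},\qquad \mathcal C_{s,k}=\frac{(T_{\mu_s}-T_\lambda)|_{H_k}}{1-q}-1 .
\end{equation}
Neither the left side nor $\cE_n(\mu_s,\pi')$ contains a power of $y$. So $\mathcal C_{s,k}$ is a finite sum of non-trivial characters of $H_k$, and $\hat a[\mathcal C_{s,k}]$ is finite and non-zero. It does not depend on $n$, $n'$ or $\pi'$. Summing \eqref{eq:shifted} against the coefficients of $P$ therefore gives
\begin{equation}\label{eq:residue}
(y^{1/2}-y^{-1/2})\,[\zeta^{k+e}]F_\lambda\Big|_{H_k}=(-1)^k\sum_{s\in\mathcal S}\hat a[\mathcal C_{s,k}]\;[\zeta^e]F_{\mu_s}\Big|_{H_k}.
\end{equation}
Under the hypotheses, the rational function $[\zeta^e]F_{\mu_{s_0}}$ vanishes on $H_k$ for every large prime $k$. These are infinitely many distinct hypersurfaces, so it is zero. This holds for all $e$.
\end{proof}

\paragraph{Reaching the column}
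Suppose that $F_\lambda=0$, where $\lambda$ has $\ell$ rows and $m\ge2$ columns. Let $s_0$ be the lowest box of the last column and let $\delta=(\ell+1,1)-s_0$. Any other removable box lies in a column to the left of $s_0$, so $\delta$ carries it out of the positive quadrant. Lemma \ref{lem:move} applies with $\mathcal S=\{s_0\}$, and gives $F_\mu=0$ for a diagram $\mu$ with $\ell+1$ rows. Repeating this step yields $F_{(1^N)}=0$. For $P=1$ and this $\delta$, equation \eqref{eq:residue} also gives the poles accumulating at $z=0$ that were mentioned in section \ref{sec:analytic}.

\paragraph{Reaching every vacuum}
We now use descending induction on the number of rows, starting from $F_{(1^N)}=0$. Let $\mu$ have $\ell<N$ rows and $m\ge2$ columns, and assume that $F$ vanishes for all diagrams with more than $\ell$ rows. Let $b$ be the lowest box of the last column of $\mu$. Form $\lambda$ by moving $b$ to $s_0=(\ell+1,1)$, and put $\delta=b-s_0$.

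Then $s_0+\delta=b\notin\lambda$. Any other removable box $s$ of $\lambda$ lies outside the first column, so $s+\delta$ lies beyond column $m$ and is not in $\lambda$. The diagram $\lambda$, and every $\mu_s$ with $s\ne s_0$, contains $s_0$ and so has more than $\ell$ rows. Lemma \ref{lem:move} gives $F_\mu=0$. This proves lemma \ref{lem:ann}. \qed

\end{document}
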